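\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[Hysteresis on a random surface]{Contact angle hysteresis on a surface with random defects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive a rate-independent model of contact angle hysteresis from the one-phase Bernoulli problem with a Poisson field of defects. In every dimension $d\geq2$, and for all but countably many amplitudes of a piecewise monotone forcing, the quasi-static motion homogenizes to a motion with deterministic receding and advancing slopes. The two slopes are distinct, however weak or dilute the defects are.
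\end{abstract}
\maketitle

\section{Introduction}

We study the slow motion of a liquid drop on a flat surface carrying microscopic random defects. On such a surface the contact line advances when the apparent contact angle exceeds one threshold, and recedes when it falls below a smaller one. Joanny and de Gennes \cite{JdG} explained this hysteresis by pinning at the defects. The rate-independent models of \cite{DGO,AD,FKP1,FKP2,CF} take the two thresholds as given. Here we obtain the thresholds, and the law of motion, by homogenizing a random model which contains no friction.

The drop is the graph of a function $u\geq0$ on $\R^d$, with wet set $\Omega(u)=\{u>0\}$. Its height is held at a value $F>0$ on a compact set $K$, and we write $U=\R^d\setminus K$. Equilibria are critical points of
\[
\J_Q[u]=\int_U|\nabla u|^2+Q^2\one_{\{u>0\}},
\]
that is, solutions of the Bernoulli problem
\begin{equation}\label{e.bernoulli}
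\Delta u=0\ \hbox{ in }\Omega(u)\cap U,\qquad |\nabla u|=Q\ \hbox{ on }\partial\Omega(u).
\end{equation}
The coefficient $Q$ is the microscopic contact slope. Defects of size $\ep$ and profile $q$ are placed according to a Poisson process $\Pi$:
\begin{equation}\label{e.medium}
Q_\ep(x)=q\big(\dist(x/\ep,\Pi)\big).
\end{equation}
As $\ep\to0$, global minimizers of the energy see only the average
\[
m=\mathbb E[Q_1(0)^2]^{1/2}.
\]
A slowly driven drop does not follow the global minimizer. It stops at the first equilibrium it meets, and these extremal equilibria are the ones we must homogenize.

\subsection{Details of the model}

We use the usual viscosity formulation of \eqref{e.bernoulli}.

\begin{definition}
Let $w\geq0$ and $Q>0$ be continuous on an open set.
\begin{enumerate}[label=(\roman*)]
\item $w$ is a \emph{supersolution} if it is superharmonic in $\Omega(w)$, and $|\nabla\varphi(x)|\leq Q(x)$ whenever $\varphi$ is smooth, $\varphi(x)=w(x)=0$, and $\varphi\leq w$ near $x$.
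\item $w$ is a \emph{subsolution} if it is subharmonic, and $|\nabla\varphi(x)|\geq Q(x)$ whenever $x\in\partial\Omega(w)$, $\varphi$ is smooth, $\varphi(x)=0$, $\nabla\varphi(x)\neq0$, and $w\leq\varphi_+$ near $x$.
\end{enumerate}
\end{definition}

\begin{definition}
A \emph{wet region} is a bounded open set $O\supset K$ each of whose components meets $K$. Among continuous $w:\R^d\to[0,F]$ with $w=F$ on $K$, define pointwise
\begin{align*}
\M^+[O,F;Q]&=\inf\{w: w\hbox{ is a supersolution in }U,\ \Omega(w)\supset O\},\\
\M^-[O,F;Q]&=\sup\{w: w\hbox{ is a subsolution in }U,\ \Omega(w)\subset O\}.
\end{align*}
In $\M^+$ we also allow $O=\emptyset$. The functions in these classes are called \emph{admissible}. We write $\Omega^\pm[O,F;Q]$ for the wet set of $\M^\pm[O,F;Q]$.
\end{definition}

\begin{definition}\label{d.evolution}
Let $0=t_0<\dots<t_N=T$, and let $F:[0,T]\to(0,\infty)$ be continuous and strictly monotone on each $[t_i,t_{i+1}]$. The \emph{quasi-static evolution} with advancing coefficient $Q_+$ and receding coefficient $Q_-$ starts from $u(0)=\M^+[\emptyset,F(0);Q_+]$ and is given by
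\[
u(t)=\M^\pm[\Omega(u(t_i)),F(t);Q_\pm]\qquad\hbox{for }t\in(t_i,t_{i+1}].
\]
The sign is $+$ if $F$ increases on this interval and $-$ if it decreases.
\end{definition}

The initial state is the drop which has spread over a dry surface. Refining the partition changes nothing: if $\pm(F_2-F_1)\geq0$, then the data $(O,F_2)$ and $(\Omega^\pm[O,F_1;Q],F_2)$ have the same admissible functions.

For constants $Q_\pm^2=1\pm\mu_\pm$ this is the obstacle solution of Feldman, Kim and Po\v{z}\'ar \cite{FKP1,FKP2}, with the constraint written in terms of wet sets. The numbers $\mu_\pm$ are friction coefficients. Our microscopic model has $Q_+=Q_-=Q_\ep$.

\subsection{Main result}

The random evolution is trapped between deterministic evolutions with slightly weaker and slightly stronger forcing.

\begin{theorem}\label{t.main}
Under Assumption \ref{a.main} there are constants $\alpha_\pm$, depending only on $d$, $q$ and the intensity of $\Pi$, such that
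\begin{equation}\label{e.interval}
\min q\leq\alpha_-\leq m<\alpha_+\leq\max q
\end{equation}
and the following holds. Let $F$ be as in Definition \ref{d.evolution}. For $\kappa>0$, let $u^\ep_\kappa$ be the evolution with forcing $\kappa F$ and $Q_+=Q_-=Q_\ep$, and let $u_\kappa$ be the evolution with forcing $\kappa F$ and $Q_\pm\equiv\alpha_\pm$. Then for every $\kappa>1$, with probability tending to one as $\ep\to0$,
\begin{equation}\label{e.sandwich}
u_{1/\kappa}(t)\leq u^\ep_1(t)\leq u_\kappa(t)\quad\hbox{in $\R^d$, for all }t\in[0,T].
\end{equation}
\end{theorem}

The limiting evolution can jump, for instance when two parts of the drop merge. This is the reason for the form of \eqref{e.sandwich}. Convergence follows from monotonicity in $\kappa$.

\begin{corollary}\label{c.convergence}
For all but countably many $\kappa$, we have $u^\ep_\kappa\to u_\kappa$ and $\one_{\Omega(u^\ep_\kappa)}\to\one_{\Omega(u_\kappa)}$ in $L^1([0,T]\times\R^d)$ in probability. If $K$ is star-shaped about the origin, then for every $F$ and every $\kappa>1$, with probability tending to one,
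\[
\kappa^{-1}\Omega(u_1(t))\subset\Omega(u^\ep_1(t))\subset\kappa\,\Omega(u_1(t))\quad\hbox{for all }t\in[0,T].
\]
\end{corollary}

The proof builds on the method of Collins and Feldman \cite{CF} for the uniqueness of minimizing movements. They apply the max-min identity for $\J$ along ordered chains of states, and find that the largest solution for one forcing lies below the smallest solution for any stronger forcing. Every monotone evolution is then trapped between shifts of a single family of elliptic problems.

We use this idea in two ways. The first is a probabilistic version of their ordering (Proposition \ref{p.zeroone}): what is wet with positive probability at one forcing is wet with high probability at any stronger forcing. With a renormalization of barriers and an inversion of the medium, this gives \eqref{e.sandwich}. The second is to apply the max-min identity along a growing chain of constrained minimizers. This distributes the energy released by the advancing drop over the surface, and gives the strict inequality in \eqref{e.interval}.

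\subsection{Literature}

Pinning in periodic media was studied by Caffarelli and Mellet \cite{CM} for capillary drops, by Caffarelli and Lee \cite{CL} for \eqref{e.bernoulli}, by Kim \cite{Kim} for a dynamic version, and by Feldman and Smart \cite{FS} on the lattice. The closest work is that of Feldman \cite{Fel}. It identifies a direction-dependent pinning interval for \eqref{e.bernoulli} with periodic $Q$, and studies limit shapes of extremal solutions and local minimizers. The argument rests on plane-like solutions whose free boundary stays at bounded distance from a hyperplane. No such solutions are available to us.

In random media, Mellet and Nolen \cite{MN} homogenized global minimizers of the capillary energy, which show no hysteresis. Caffarelli, Lee and Mellet \cite{CLM} treated a related flame model in one dimension. For linear elastic models of an interface, pinning at small positive force was proved in \cite{DDS,DST}. Bodineau and Teixeira \cite{BT} gave a finite-size criterion for ballistic motion of discrete interfaces. Fischer and Ingmanns \cite{FI1,FI2} have recently obtained quantitative homogenization, and a criterion for ballistic motion, for forced curvature flow through random obstacles. As far as we know, the extremal solutions of \eqref{e.bernoulli} had not been homogenized in any random medium with a finite range of dependence in $d\geq2$. The lack of a microscopic derivation of the friction law is pointed out in \cite{CF}.

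We borrow several other ideas. Discretizing a Poisson process in order to use a sharp threshold theorem follows Bollob\'as and Riordan \cite{BR}. Our use of small translations is in the spirit of \cite{BKS}. Benjamini and Schramm \cite{BS} exploited conformal maps in a Poisson model. The renormalization in Lemma \ref{l.criterion} is of a type familiar from percolation, compare \cite{BT}. Inequality \eqref{e.greedy} underlies Edmonds' greedy algorithm \cite{Ed}. Obstructing families of minimizers by a local pattern in the coefficient goes back to Bangert \cite{Ban}, see also \cite{FM}. The interpretation of hysteresis as energy lost per unit area is from \cite{JdG}.

\subsection{Open questions and challenges}

We use the Poisson structure, the isotropy and the monotonicity of \eqref{e.medium}. General media with finite range of dependence remain open, and we obtain no rate of convergence. We expect that $\alpha_-<m$, but we prove strict inequality only on the advancing side. It would also be interesting to find the size of $\alpha_+-\alpha_-$ for dilute defects and compare it with the prediction of \cite{JdG}.

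Our limit is the obstacle solution. It agrees with the energy solutions studied in \cite{CF} under the star-shapedness hypotheses of \cite{FKP1,FKP2}, but in general the two notions have different jump laws. The full capillary energy has no Kelvin transform and would need a substitute for Lemma \ref{l.inversion}.

\section{Preliminaries}

The following hypotheses hold throughout.

\begin{assumption}\label{a.main}~
\begin{enumerate}[label=(\roman*)]
\item $d\geq2$, and $\Pi$ is a Poisson process on $\R^d$ of intensity $\lambda>0$.
\item $q:[0,\infty]\to[\Lambda^{-1},\Lambda]$ is Lipschitz, monotone, constant on $[1,\infty]$, and $q(0)\neq q(1)$.
\item $K=K_0+\overline B_{r_0}$ for a nonempty compact set $K_0$ and some $r_0>0$.
\end{enumerate}
\end{assumption}

Condition (iii) holds for the closure of any bounded $C^2$ domain. By (ii),
\begin{equation}\label{e.loglip}
|\log q(st)-\log q(t)|\leq C|\log s|\quad\hbox{for }s>0,\ t\geq0.
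\end{equation}
In this section coefficients take values in $[\Lambda^{-1},\Lambda]$. We abbreviate $\M^\pm[O,F;Q_\ep]$ to $\M^\pm_\ep[O,F]$, and similarly for $\Omega^\pm$. To avoid questions of measurability, $\PP$ denotes outer probability. An event holds \emph{with high probability} (w.h.p.) if $\PP$ of its complement tends to zero as $\ep\to0$.

Minima of supersolutions are supersolutions, and maxima of subsolutions are subsolutions. An admissible supersolution attains its maximum on $K$, so it is a supersolution in all of $\R^d$. The functions $\M^\pm[O,F;Q]$ are nondecreasing in $O$ and $F$, and nonincreasing in $Q$.

The radial solutions with unit slope, a hole and a drop, are
\[
H_\rho(x)=\rho^{d-1}\Big(\int_\rho^{|x|}t^{1-d}dt\Big)_+,\qquad D_\rho(x)=\rho^{d-1}\Big(\int_{|x|}^\rho t^{1-d}dt\Big)_+ .
\]
On their respective wet sets,
\begin{equation}\label{e.radial}
\Big(\frac\rho{|x|}\Big)^{d-1}\leq\frac{H_\rho(x)}{|x|-\rho}\leq1,\qquad 1\leq\frac{D_\rho(x)}{\rho-|x|}\leq\Big(\frac\rho{|x|}\Big)^{d-1}.
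\end{equation}

\begin{lemma}\label{l.radial}~
\begin{enumerate}[label=(\roman*)]
\item Let $w$ be a supersolution in $\R^d$, $M>\Lambda$ and $r<\rho$. If $w\geq MD_\rho$ on $\partial B_r$, then $w\geq MD_\rho$ outside $B_r$.
\item Let $w\in C(\overline B_1)$ be a subsolution in $B_1$ which vanishes on $B_{1/2}$, and let $0<s<1/2$. If $w\leq2^{-d}\Lambda^{-1}s$, then $w=0$ on $B_{1-s}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $w$ has no zero in $B_\rho\setminus B_r$, use the maximum principle. Otherwise let $\rho'<\rho$ be the smallest radius of such a zero. Then $w\geq MD_{\rho'}$ outside $B_r$, which violates the supersolution condition at that zero.

(ii) Let $B_\rho$ be the largest centered ball on which $w=0$. If $\rho<1-s$, then $w\leq(2\Lambda)^{-1}H_\rho$ by \eqref{e.radial} and the maximum principle. This violates the subsolution condition at a point of $\partial B_\rho\cap\partial\Omega(w)$.
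\end{proof}

A \emph{collar} of height $F$ is a function
\[
\psi=F\wedge\max_{y\in K_0}MD_\rho(\cdot-y),\quad\hbox{where $M>\Lambda$ and $MD_\rho=F$ on }\partial B_{r_0}.
\]
It is continuous, equals $F$ on $K$, and is a subsolution in $U$. Its support shrinks to $K$ as $M\to\infty$. By Lemma \ref{l.radial}(i) it lies below every admissible supersolution with forcing $F$.

The next facts are variants of standard properties of Perron solutions \cite{Caf,Fel}. They are proved in Appendix \ref{s.appendix}.

\begin{lemma}\label{l.basic}
Let $u=\M^\pm[O,F;Q]$. Then $\Omega(u)$ is a wet region and $u$ is harmonic in $\Omega(u)\cap U$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item If the sign is $+$, or if $\partial O$ is smooth, then $u$ is admissible. Its modulus of continuity and the diameter of its support are bounded independently of $Q$.
\item If the sign is $+$, $u(x)>0$, and $\overline B_r(x)$ is disjoint from $K\cup O$, then $\max_{\overline B_r(x)}u\geq c(d,\Lambda)r$.
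\item If $u'$ is another function of the form $\M^\pm$, with forcing $F'\geq F$ and $\Omega(u')\supset\Omega(u)$, then $u'\geq u$.
\end{enumerate}
\end{lemma}

We write $(O,F)\prec(O',F')$ if $F<F'$ and $\overline O\subset O'$. Here either both sets are wet regions, or both are empty. Between two such pairs there is always a third, with smooth boundary. A strict increase of the data absorbs small changes of the medium.

\begin{lemma}\label{l.strict}
Let $(O,F)\prec(O',F')$. There is $\eta>0$ such that, if $Sx=sx+z$ with $|s-1|+|z|\leq\eta$ and $Q'\circ S\leq(1+\eta)Q$, then
\[
S\,\Omega^\pm[O,F;Q]\subset\Omega^\pm[O',F';Q'].
\]
In particular, $\Omega^\pm[O,F;Q]\Subset\Omega^\pm[O',F';Q]$ when $Q$ is constant.
\end{lemma}
\begin{proof}
Let $\sigma=(F'/F)^{1/2}$. Let $\psi$ be a collar of height $F'$, supported in $O'$ if the sign is $-$. Choose $\eta$ so small that $(1+\eta)^2\leq\sigma$, $SO\subset O'$, and $\psi>\sigma F$ on $SK$. If $w'$ is an admissible supersolution for $(O',F';Q')$, then $F\wedge(\sigma^{-1}w'\circ S)$ is one for $(O,F;Q)$. If $w$ is an admissible subsolution for $(O,F;Q)$, then $\psi\vee(\sigma w\circ S^{-1})$ equals $\psi$ near $SK$, and so it is one for $(O',F';Q')$.
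\end{proof}

\subsection{Results from the literature}

The first result is \cite[Lemma 11.17]{CS}.

\begin{lemma}\label{l.expansion}
Let $u\geq0$ be continuous near $y\in\partial\Omega(u)$ and harmonic where positive.
\begin{enumerate}[label=(\roman*)]
\item Suppose $u$ is Lipschitz and a ball in $\Omega(u)$ has $y$ on its boundary, with inner normal $\nu$. Then for some $\beta>0$, $u(y+\xi)=\beta\,\xi\cdot\nu+o(|\xi|)$ in every cone $\{\xi\cdot\nu\geq c|\xi|\}$, $c>0$.
\item Suppose a ball in $\{u=0\}$ has $y$ on its boundary, with outer normal $\nu$. Then for some $\beta\geq0$, $u(y+\xi)=\beta(\xi\cdot\nu)_++o(|\xi|)$.
\end{enumerate}
\end{lemma}

If $u$ is a supersolution with $Q\equiv\alpha$, then $\beta\leq\alpha$ in (i). If it is a subsolution, then $\beta\geq\alpha$ in (ii). To see this, fix a small $\theta$ and then a small $\rho$, and apply the maximum principle in an annulus of width $\theta\rho$. Near $y$ we get $u\geq(\beta-C\theta)D_\rho(\cdot-y-\rho\nu)$ in the first case, and $u\leq(\beta+C\theta)H_\rho(\cdot-y+\rho\nu)$ in the second.

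Now let $Q$ be only measurable, and let $\J_Q$ be integrated over an open set $V$. We call $0\leq w\in H^1(V)$ a \emph{$\delta$-minimizer} if $\J_Q[w]\leq\J_Q[v]+\delta$ for all $v\geq0$ which agree with $w$ outside a compact subset of $V$. It is a \emph{minimizer} if $\delta=0$, and an \emph{inward minimizer} if the inequality holds with $\delta=0$ for those $v\leq w$. The next lemma collects classical facts, see \cite[Section 3]{AC}, \cite{Caf} and \cite[Chapters 3--7]{Vel}.

\begin{lemma}\label{l.minimizers}~
\begin{enumerate}[label=(\roman*)]
\item If $w$ is an inward minimizer, $x\in\supp w$ and $B_r(x)\Subset V$, then $\int_{B_r(x)}w^2\geq c(d,\Lambda)r^{d+2}$.
\item A minimizer is locally Lipschitz and harmonic where positive. On a connected open $V'\Subset V$ containing a zero, its Lipschitz constant is at most $C(d,\Lambda,V',V)$. It is continuous up to a smooth part of $\partial V$ on which it is constant. If $Q$ is Lipschitz, it is a subsolution and a supersolution.
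\item Let $w_n$ be $\delta_n$-minimizers of $\J_{Q_n}$, with $\delta_n\to0$, $Q_n\to Q$ a.e., and $w_n\rightharpoonup w$ in $H^1_{\rm loc}(V)$. Then $w$ is a minimizer of $\J_Q$ in every $V'\Subset V$.
\end{enumerate}
\end{lemma}

For (iii), compare $w_n$ with $\zeta v+(1-\zeta)w_n$, where $\zeta$ is a cutoff equal to one near $\supp(v-w)$. Lower semicontinuity gives $\J_Q[w]\leq\J_Q[v]+\Lambda^2|\{0<\zeta<1\}|$, and the last term can be made arbitrarily small.

The \emph{total influence} of an event $G\subset\{0,1\}^n$ under the Bernoulli measure $\PP_p$ is the expected number of coordinates whose flip changes $\one_G$. For monotone $G$ it equals $|\frac{d}{dp}\PP_p(G)|$, by Russo's formula.

\begin{theorem}[Friedgut \cite{Fr}, see also {\cite[Section 10.3]{OD}}]\label{t.junta}
Let $p_0\leq p\leq1-p_0$ and $\delta>0$. If $G$ has total influence at most $A$, then there is an event $G'$, depending on at most $N(p_0,A,\delta)$ coordinates, with $\PP_p(G\triangle G')\leq\delta$.
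\end{theorem}

We close the section by deducing the corollary from Theorem \ref{t.main}.

\begin{proof}[Proof of Corollary \ref{c.convergence}]
The function $\kappa\mapsto\int_0^T\int(u_\kappa+\one_{\Omega(u_\kappa)})$ is finite and nondecreasing, so it has countably many discontinuities. For $\sigma>1$, the theorem applied to $\kappa F$ puts $u^\ep_\kappa$ between $u_{\kappa/\sigma}$ and $u_{\kappa\sigma}$ w.h.p. The same bounds hold for $u_\kappa$. At a point of continuity we conclude by letting $\sigma\downarrow1$.

Let $K$ be star-shaped and $\kappa>1$. We claim that $\Omega(u_\kappa(t))\subset\kappa\,\Omega(u_1(t))$, and argue by induction over the intervals of monotonicity. At time $0$ and on an increasing interval, if $w$ is admissible for $u_1(t)$ then $\kappa w(\cdot/\kappa)$ is admissible for $u_\kappa(t)$. On a decreasing interval, if $w$ is admissible for $u_\kappa(t)$ then $\psi\vee\kappa^{-1}w(\kappa\,\cdot)$ is admissible for $u_1(t)$, where $\psi$ is a thin collar of height $F(t)$. Now apply the claim to $F$ and to $F/\kappa$, and use \eqref{e.sandwich}.
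\end{proof}

\section{Homogenization for piecewise monotone forcing}

We begin with the probabilistic counterpart of \cite[Lemma 3.3]{CF}. The point is that a small change of the intensity is a small dilation, which Lemma \ref{l.strict} absorbs.

\begin{proposition}\label{p.zeroone}
Let $(O,F)\prec(O',F')$ and let $B'\Subset B$ be balls. If $\PP(B\subset\Omega^\pm_\ep[O,F])\geq c>0$ along a sequence $\ep\to0$, then $B'\subset\Omega^\pm_\ep[O',F']$ w.h.p.\ along that sequence.
\end{proposition}
\begin{proof}
Choose $(O,F)\prec(O'',F'')\prec(O',F')$ and $B'\Subset B''\Subset B$. Take $\eta$ from Lemma \ref{l.strict} for both steps, so small that also $B''\subset SB$ and $B'\subset SB''$ for the maps $S$ in that lemma.

For $\omega\subset h\Z^d$ put $Q^\omega(x)=q(\dist(x/\ep,\omega))$, and let
\[
G=\{\omega:B''\subset\Omega^\pm[O'',F'';Q^\omega]\}.
\]
This event is monotone because $q$ is. It depends on finitely many sites, since the admissible functions may be restricted to those supported in a fixed ball.

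Let $\omega_s$ be the set of $y\in h\Z^d$ such that $y+[0,h)^d$ meets $s\Pi$. It is a Bernoulli configuration with parameter $p(s)=1-\exp(-\lambda s^{-d}h^d)$. By \eqref{e.loglip} and the Lipschitz continuity of $q$, we can fix $h$ and a compact interval $I$ around $1$, independent of $\ep$, such that for $s\in I$ we have $|s^{\pm1}-1|\leq\eta/2$ and
\[
(1+\eta)^{-1}Q_\ep(x)\leq Q^{\omega_s}(sx)\leq(1+\eta)Q_\ep(x).
\]
Apply Lemma \ref{l.strict} with $Sx=sx+\ep z$, and then with $Sx=x/s$. For $z\in h\Z^d$ with $\ep|z|\leq\eta/2$ we get
\begin{align}
B\subset\Omega_\ep^\pm[O,F]\ &\Longrightarrow\ \omega_s+z\in G,\label{e.imp1}\\
\omega_s\in G\ &\Longrightarrow\ B'\subset\Omega^\pm_\ep[O',F'].\label{e.imp2}
\end{align}

By Russo's formula there is $s=s(\ep)\in I$ at which the total influence of $G$ is at most $1/|p(I)|$. Fix $n$ and let $\delta=c/(2n)$. Theorem \ref{t.junta} gives an event $G'$ depending on a set of at most $N$ sites, with $N$ independent of $\ep$. We can choose $z_1,\dots,z_n$ among $0,he_1,\dots,nN^2he_1$ so that the events $\{\omega_s+z_i\in G'\}$ depend on disjoint sets of sites, since each choice excludes at most $N^2$ others. These events are independent. For small $\ep$, \eqref{e.imp1} therefore gives
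\[
c\leq\PP(\omega_s+z_i\in G\hbox{ for all }i)\leq\big(\PP(\omega_s\in G)+\delta\big)^n+n\delta.
\]
Thus $\PP(\omega_s\in G)\geq(c/2)^{1/n}-c/(2n)$. The right side tends to one as $n\to\infty$, and \eqref{e.imp2} finishes the proof.
\end{proof}

\subsection{Barriers and the critical slopes}

We define $\alpha_\pm$ through barriers in thin shells. From now on $0<\theta\leq\theta_0$, where $\theta_0(d)$ is small.

\begin{definition}
Let $A(R,\theta)=\{Re^{-\theta}<|x|<Re^\theta\}$. Declare one boundary sphere the \emph{wet face} and the other the \emph{dry face}. The sphere $\partial B_R$ cuts $\overline{A(R,\theta)}$ into a closed \emph{wet half} and a closed \emph{dry half}. Let $w$ be continuous on the closed shell.
\begin{enumerate}[label=(\roman*)]
\item $w$ is a \emph{$+$barrier of slope $\alpha$} if it is a supersolution in the shell, $w\geq\alpha\theta R$ on the wet face, and $w=0$ on the dry half.
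\item $w$ is a \emph{$-$barrier of slope $\alpha$} if it is a subsolution in the shell, $w\leq\alpha\theta R$ on the wet face, $w>0$ on the wet half, and $w=0$ near the dry face.
\end{enumerate}
A $+$barrier is \emph{standard} if the wet face is the outer one. A $-$barrier is \emph{standard} if the wet face is the inner one. Barriers with the other orientation are \emph{reversed}.
\end{definition}

Let $X_+(R,\theta;Q)$ be the supremum of the slopes of standard $+$barriers, and $X_-(R,\theta;Q)$ the infimum of the slopes of standard $-$barriers. Define $X^*_\pm$ in the same way with reversed barriers. These quantities are nondecreasing and $1$-homogeneous in $Q$. Hence they are continuous for the uniform norm of $\log Q$, and in particular measurable. Put
\[
p_+(R,\theta,\alpha)=\PP(X_+(R,\theta;Q_1)\leq\alpha),\qquad p_-(R,\theta,\alpha)=\PP(X_-(R,\theta;Q_1)\geq\alpha).
\]
By scaling and stationarity, the shell $z+A(\rho,\theta)$ carries a standard $\pm$barrier of slope $\alpha$ for $Q_\ep$ with probability at least $1-p_\pm(\rho/\ep,\theta,\alpha)$.

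Standard barriers can be glued along a free boundary.

\begin{lemma}\label{l.glue}
Let $v\geq0$ be continuous in an open set $V$. Suppose that $\partial\Omega(v)\cap V$ is covered by finitely many balls $\overline B_{R_i}(z_i)$, with $\overline B_{R_ie^\theta}(z_i)\subset V$. Suppose that each $z_i+A(R_i,\theta)$ carries a standard $\pm$barrier $w_i$ of slope $\alpha$. According to the sign, assume:
\begin{enumerate}
\item[$(+)$] $v$ is superharmonic in $\Omega(v)$, and $v<\alpha\theta R_i$ on $\partial B_{R_ie^\theta}(z_i)$;
\item[$(-)$] $v$ is subharmonic, and $v>\alpha\theta R_i$ on $\overline B_{R_ie^{-\theta}}(z_i)$.
\end{enumerate}
Then there is a supersolution $w\leq v$, respectively a subsolution $w\geq v$, in $V$ which equals $v$ outside $\bigcup_iB_{R_ie^\theta}(z_i)$.
\end{lemma}
\begin{proof}
Extend each $w_i$ by zero across its dry face. Let $w(x)$ be the minimum, respectively the maximum, of $v(x)$ and those $w_i(x)$ which are defined. By the strict inequalities, $w_i$ does not contribute near its wet face. So $w$ is continuous, and it is superharmonic where positive, respectively subharmonic.

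In case $(+)$, a zero of $w$ is a zero of some $w_i$ or an interior point of $\{v=0\}$. The slope condition holds in either event. In case $(-)$, each point of $\partial\Omega(v)\cap V$ lies in a wet half, where $w>0$. Hence every point of $\partial\Omega(w)\cap V$ belongs to some $\partial\Omega(w_i)$, and the slope condition is inherited from $w_i$.
\end{proof}

If barriers are likely at one scale, then they are likely at all large scales.

\begin{lemma}\label{l.criterion}
Let $c_0(\theta)=\frac12(\theta/2)^{8d}$. There is $C_0(d)$ such that, if $p_\pm(R,\theta,\alpha)\leq c_0(\theta)$ for one $R\geq1$, then
\[
\lim_{L\to\infty}p_\pm(L,\theta',e^{\mp C_0\theta}\alpha)=0\quad\hbox{for every }\theta'\leq\theta.
\]
\end{lemma}
\begin{proof}
Constants in this proof depend only on $d$. We first show that for $\theta,\theta'\leq\theta_0$, $R\geq1$ and $L\geq R/\theta'^2$,
\begin{equation}\label{e.renorm}
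p_\pm\big(L,\theta',e^{\mp C(\theta+\theta')}\alpha\big)\leq\Big[C\Big(\frac{L}{\theta^2R}\Big)^{d-1}p_\pm(R,\theta,\alpha)\Big]^2.
\end{equation}
For $j=1,2$ let $\rho_j=L+10jR$. Choose a $\theta^2R$-net of at most $C(L/\theta^2R)^{d-1}$ points $z$ on the sphere of radius $\rho_j-(1-\theta^2)R$. The balls $\overline B_R(z)$ cover $\partial B_{\rho_j}$. The values of $X_\pm$ in the shells $z+A(R,\theta)$ depend only on the points of $\Pi$ within $4R$ of $\partial B_{\rho_j}$. So the two families are independent. Outside an event bounded by the right side of \eqref{e.renorm}, all shells in one family carry standard barriers of slope $\alpha$. Let $\rho$ be the corresponding $\rho_j$.

For the sign $+$, take $v=\beta H_\rho$ with $\beta=e^{-C\theta}\alpha$. By \eqref{e.radial}, on $\partial B_{Re^\theta}(z)$ we have
\[
v\leq\beta(e^\theta-1+\theta^2)R<\alpha\theta R.
\]
Lemma \ref{l.glue} gives a supersolution which vanishes on $\overline B_L$. On $\partial B_{Le^{\theta'}}$ it equals $v\geq\beta e^{-(d-1)\theta'}(\theta'L-20R)\geq\beta e^{-C\theta'}\theta'L$.

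For the sign $-$, take $v=\beta D_\rho$ with $\beta=e^{C\theta}\alpha$. On $\overline B_{Re^{-\theta}}(z)$ we have
\[
v\geq\beta(1-\theta^2-e^{-\theta})R>\alpha\theta R.
\]
The glued subsolution is positive on $\overline B_L\setminus\{0\}$ and vanishes outside $B_{L+23R}\Subset B_{Le^{\theta'}}$. On $\partial B_{Le^{-\theta'}}$ it equals $v\leq\beta e^{C\theta'}\theta'L$. In both cases we have a standard barrier in $A(L,\theta')$, which proves \eqref{e.renorm}.

Now let $\theta^{(k)}=2^{-k}\theta$, $R_0=R$ and $R_{k+1}=R_k/(\theta^{(k+1)})^2$. Let $p_k$ be the probabilities obtained by iterating \eqref{e.renorm}. The slope changes by a total factor of at most $e^{C\theta}$, and $p_{k+1}\leq(\theta^{(k)})^{-8d}p_k^2$ if $\theta_0$ is small. The numbers $a_k=(\theta^{(k+1)})^{-8d}p_k$ satisfy $a_{k+1}\leq a_k^2$ and $a_0\leq1/2$. Therefore $p_k\leq2^{-2^k}$.

Given $\theta'$ and a large $L$, choose $k$ with $R_{k+1}\leq L<R_{k+2}$, and apply \eqref{e.renorm} once more from the scale $R_k$. The prefactor grows only exponentially in $k$, so the bound tends to zero.
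\end{proof}

\begin{definition}
Say that $\alpha$ is \emph{$\pm$pinned} if $\lim_{R\to\infty}p_\pm(R,\theta,\alpha)=0$ for all sufficiently small $\theta$. Set
\[
\alpha_+=\sup\{\alpha:\alpha\hbox{ is $+$pinned}\},\qquad\alpha_-=\inf\{\alpha:\alpha\hbox{ is $-$pinned}\}.
\]
We write $\M^\pm_0[O,F]=\M^\pm[O,F;\alpha_\pm]$, and similarly $\Omega_0^\pm[O,F]$.
\end{definition}

Every $\alpha<\alpha_+$ is $+$pinned, and every $\alpha>\alpha_-$ is $-$pinned. The barriers $(\min q)H_R$ and $(\max q)D_{Re^{\theta^2}}$ show that $\alpha_+\geq\min q$ and $\alpha_-\leq\max q$. Conversely, touch a standard barrier by a multiple of $H_\rho$, respectively $D_\rho$, at its outermost free boundary point. This gives $X_+\leq e^{C\theta}\max q$ and $X_-\geq e^{-C\theta}\min q$. Thus $\alpha_\pm\in[\min q,\max q]$.

At this stage it is conceivable that convex and concave fronts have different thresholds. The next lemma excludes this by turning a shell inside out.

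\begin{lemma}\label{l.inversion}
Let $\pm(\alpha-\alpha_\pm)>0$ and let $\theta$ be sufficiently small. For all large $R$, with probability at least $c_0(\theta)$, the shell $A(R,\theta)$ carries no reversed $\pm$barrier of slope $\alpha$ for $Q_1$.
\end{lemma}
\begin{proof}
For a point set $P$ write $Q_P=q(\dist(\cdot,P))$. We write $a\approx b$ if $|\log(a/b)|\leq C\theta$, with $C=C(d,q)$. For large $R$, the restriction of $Q_P$ to $A=A(R,\theta)$ depends only on $P\cap A'$, where $A'=A(R,2\theta)$.

Let $\iota(x)=R^2x/|x|^2$. The set $\Pi^*=\iota(\Pi\cap A')$ is a Poisson process on $A'$ of intensity $\lambda(R/|x|)^{2d}$. Since $|\iota x-\iota y|=R^2|x-y|/(|x||y|)$, \eqref{e.loglip} gives $Q_{\Pi^*}\approx Q_\Pi\circ\iota$ on $A$.

The Kelvin transform $w\mapsto(R/|x|)^{d-2}w\circ\iota$ preserves subharmonicity and superharmonicity. Applying it also to test functions, we see that it maps sub- and supersolutions for $Q$ to sub- and supersolutions for $(R/|x|)^dQ\circ\iota$. It exchanges the two faces of $A$. Therefore
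\[
X_\pm(R,\theta;Q_{\Pi^*})\approx X_\pm^*(R,\theta;Q_\Pi).
\]
On $A'$ we can couple $\Pi^*$ between homogeneous Poisson processes of intensities $\lambda e^{-4d\theta}$ and $\lambda e^{4d\theta}$. As $X_\pm$ is monotone in the point set, its value for $\Pi^*$ lies between its values for these two processes. They have the laws of $s\Pi$ with $s=e^{4\theta}$ and $s=e^{-4\theta}$. By scaling and \eqref{e.loglip},
\[
X_\pm(R,\theta;Q_{s\Pi})\approx X_\pm(R/s,\theta;Q_\Pi).
\]

If the conclusion failed for one large $R$, we would thus have $p_\pm(R/s,\theta,e^{\mp C\theta}\alpha)\leq c_0(\theta)$ for one of the two values of $s$. By Lemma \ref{l.criterion}, the slope $e^{\mp(C+C_0)\theta}\alpha$ would be $\pm$pinned. For small $\theta$ this contradicts the definition of $\alpha_\pm$.
\end{proof}

\subsection{Monotone forcing}

Lemma \ref{l.inversion} says that beyond the critical slope a spherical front moves somewhere, with positive probability. We now show that it moves everywhere, with high probability.

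\begin{proposition}\label{p.cell}
Given $\alpha$, the following hold for all sufficiently small $\theta$.
\begin{enumerate}[label=(\roman*)]
\item Let $\alpha>\alpha_+$ and $K=\overline B_{e^{-\theta}}$. There is $\gamma>0$ such that w.h.p.\ $\M^+_\ep[\emptyset,\alpha\theta]\geq\gamma$ on the $\gamma$-neighborhood of $\partial B_{1-\theta^2}$.
\item Let $0<\alpha<\alpha_-$, $K=\{e^\theta\leq|x|\leq2\}$ and $O=\{e^{-\theta/3}<|x|<3\}$. Then w.h.p.\ $\M^-_\ep[O,\alpha\theta]=0$ on $B_{1-\theta^2}$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Fix $\alpha'\in(\alpha_+,\alpha)$. Put $u=\M^+_\ep[\emptyset,\alpha'\theta]$ and $\Sigma=\partial B_{1-\theta^2}$. If $u$ vanishes outside $B_1$, it is a reversed $+$barrier of slope $\alpha'$ in $A(1,\theta)$. So by Lemma \ref{l.inversion}, for small $\ep$ and with probability at least $c_0(\theta)$, we have $u(x)>0$ for some $|x|\geq1$.

On this event Lemma \ref{l.basic}(ii) gives $u\geq c\theta^2$ somewhere in $\overline B_{\theta^2}(x)$. By the maximum principle the same holds somewhere on $\Sigma$. By equicontinuity, $\Omega(u)$ then contains a ball of radius $3r$ centered on $\Sigma$, with $0<r<\theta^2$ independent of $\ep$. Take a union bound over an $r$-net of $\Sigma$ and use rotation invariance. We find $c'>0$ such that
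\[
\PP(B_{2r}(y)\subset\Omega(u))\geq c'\quad\hbox{for every $y\in\Sigma$ and all small }\ep.
\]
By Proposition \ref{p.zeroone}, $B_r(y)\subset\Omega^+_\ep[\emptyset,\alpha\theta]$ w.h.p. Lemma \ref{l.basic}(ii) and Harnack's inequality then give $\M^+_\ep[\emptyset,\alpha\theta]\geq cr$ on $B_{r/2}(y)$. Finitely many such balls cover a neighborhood of $\Sigma$.

(ii) Fix $\alpha'\in(\alpha,\alpha_-)$. Put $O'=\{e^{-\theta/2}<|x|<4\}$ and $A=\{1\leq|x|\leq e^\theta\}$. If $\M^-_\ep[O',\alpha'\theta]$ is positive on $A$, it is a reversed $-$barrier of slope $\alpha'$. So for small $\ep$ it has a zero in $A$ with probability at least $c_0(\theta)$.

Fix $r>0$ and cover $A$ by finitely many balls $B_r(y)$ with $y\in A$. Every sequence $\ep\to0$ has a subsequence along which, for one such $y$,
\[
\PP\big(B_r(y)\not\subset\Omega^-_\ep[O',\alpha'\theta]\big)\geq c'>0.
\]
It suffices to prove the claim along this subsequence. By the contrapositive of Proposition \ref{p.zeroone}, the function $u=\M^-_\ep[O,\alpha\theta]$ has a zero in $B_{2r}(y)$ w.h.p. The same holds for every rotation of $y$. Hence w.h.p.\ each point of $\partial B_{|y|}$ is within $3r$ of a zero of $u$.

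If $r$ is small, equicontinuity gives $u\leq2^{-d}\Lambda^{-1}\theta^2$ on this sphere, and therefore on $\overline B_1$. Since $u=0$ on $B_{1/2}$, Lemma \ref{l.radial}(ii) applies.
\end{proof}

We can now compare the random and homogenized problems in any geometry.

\begin{proposition}\label{p.step}
Let $(O,F)\prec(O',F')$. With high probability,
\[
\Omega_\ep^\pm[O,F]\subset\Omega_0^\pm[O',F']\quad\hbox{and}\quad\Omega_0^\pm[O,F]\subset\Omega_\ep^\pm[O',F'].
\]
\end{proposition}
\begin{proof}
By enlarging $O$ we may assume that $\partial O$ is smooth. Let $\sigma=(F'/F)^{1/2}$. The first two steps use barriers and the last two use Proposition \ref{p.cell}.

\emph{Step 1: $\Omega^+_\ep[O,F]\subset\Omega^+_0[O',F']$.} Let $u=\M^+_0[O',F']$ and
\[
v=F\wedge\sigma^{-1}\min_{|z|\leq r}u(\cdot+z).
\]
For small $r$, the function $v$ equals $F$ on $K$, is positive on $\overline O$, and is superharmonic where positive.

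Let $x\in\partial\Omega(v)$. Then $B_r(x)\subset\Omega(u)$, and $u(y)=0$ for some $y\in\partial B_r(x)$. Put $\nu=(x-y)/r$. For $x'$ near $x$, we bound $\sigma v(x')$ by the value of $u$ at the point of the segment $[y,x']$ at distance $(|x'-y|-r)_+$ from $y$. The function $u$ is Lipschitz near $y$ (see Appendix \ref{s.appendix}), so Lemma \ref{l.expansion}(i) gives
\[
v(x+\xi)\leq\sigma^{-1}\alpha_+(\xi\cdot\nu)_++o(|\xi|).
\]
Fix $\alpha\in(\sigma^{-1}\alpha_+,\alpha_+)$. Choose $\theta$ so small that $p_+(R,\theta,\alpha)\to0$ and $\sigma^{-1}\alpha_+(e^\theta-1+\theta^2)<\alpha\theta$. For small $\rho=\rho(x)$ and $z=x-(1-\theta^2)\rho\nu$, we have $x\in B_\rho(z)$ and $v<\alpha\theta\rho$ on $\partial B_{\rho e^\theta}(z)$. Also $\overline B_{\rho e^\theta}(z)$ misses $K\cup\overline O$.

Finitely many of the balls $B_\rho(z)$ cover $\partial\Omega(v)$, and w.h.p.\ all their shells carry barriers. Lemma \ref{l.glue} gives an admissible supersolution $w\leq v\leq u$ for $(O,F;Q_\ep)$.

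\emph{Step 2: $\Omega^-_0[O,F]\subset\Omega^-_\ep[O',F']$.} Let $u=\M^-_0[O,F]$, let $\psi$ be a collar of height $F'$ supported in $\Omega(u)$, and set
\[
v=\psi\vee\sigma\max_{|z|\leq r}u(\cdot+z).
\]
For small $r$ we have $\psi>\sigma F$ on $K+\overline B_r$, so $v$ is subharmonic in $U$. Also $\Omega(v)=\Omega(u)+B_r\Subset O'$.

If $x\in\partial\Omega(v)$, then $B_r(x)$ touches $\Omega(u)$ from outside at some point $y$. With $\nu=(y-x)/r$, Lemma \ref{l.expansion}(ii) gives
\[
v(x+\xi)\geq\sigma u(y+\xi)\geq\sigma\alpha_-\,\xi\cdot\nu-o(|\xi|).
\]
Fix $\alpha\in(\alpha_-,\sigma\alpha_-)$. Choose $\theta$ so small that $p_-(R,\theta,\alpha)\to0$ and $\sigma\alpha_-(1-\theta^2-e^{-\theta})>\alpha\theta$. For small $\rho$ and $z=x+(1-\theta^2)\rho\nu$, we have $x\in B_\rho(z)$, $v>\alpha\theta\rho$ on $\overline B_{\rho e^{-\theta}}(z)$, and $\overline B_{\rho e^\theta}(z)\subset O'\setminus K$. Take a finite subcover. Lemma \ref{l.glue} gives w.h.p.\ an admissible subsolution $w\geq v\geq u$ for $(O',F';Q_\ep)$.

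\emph{Reduction for the other two inclusions.} Consider the conclusions of Proposition \ref{p.cell} for rational $\alpha,\theta$, with the sets there dilated by a rational $\rho$ and centered at a rational $z$, and with heights multiplied by $\rho$. These are countably many events, each of which holds w.h.p. Enumerate them. If one of the remaining inclusions does not hold w.h.p., then there are $\ep_n\to0$ and realizations $\Pi_n$ for which the first $n$ events hold and the inclusion fails. We show that this is impossible.

\emph{Step 3: $\Omega^+_0[O,F]\subset\Omega^+_\ep[O',F']$.} Along a subsequence, $u_n=\M^+_{\ep_n}[O',F']$ converges uniformly to some $u$. The limit equals $F'$ on $K$ and is superharmonic in $\Omega(u)$ and in $O'$. Hence it is positive on $O'$.

Suppose that $\varphi$ touches $u$ from below at a zero $x$, with $|\nabla\varphi(x)|>\alpha>\alpha_+$ and $\alpha$ rational. Let $\nu$ be the direction of $\nabla\varphi(x)$. For small $\theta$, then small $\rho$, and $z=x+(1-\theta^2)\rho\nu$,
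\[
u\geq|\nabla\varphi(x)|(1-\theta^2-e^{-\theta})\rho-C\rho^2>\alpha\theta\rho\quad\hbox{on }\overline B_{\rho e^{-\theta}}(z).
\]
We may take $\theta,\rho$ rational. We may also move $z$ by less than $\gamma\rho$ to a rational point, keeping $u>\alpha\theta\rho$ on the ball. For large $n$, the function $u_n\wedge\alpha\theta\rho$ is admissible in the corresponding copy of Proposition \ref{p.cell}(i). So $u_n(x)\geq\gamma\rho$, which contradicts $u(x)=0$.

Thus $u$ is admissible for $\M^+_0[O',F']$. By Lemma \ref{l.strict} it is positive on the closure of $\Omega^+_0[O,F]$. The same then holds for $u_n$ when $n$ is large, a contradiction.

\emph{Step 4: $\Omega^-_\ep[O,F]\subset\Omega^-_0[O',F']$.} Along a subsequence, $u_n=\M^-_{\ep_n}[O,F]$ converges uniformly to some $u$, and $\supp u_n$ converges in Hausdorff distance to a compact set $W\subset\overline O$. The function $u$ is subharmonic in $U$ and vanishes off $W$. We do not know that $W=\supp u$, so we keep track of both.

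We claim that
\begin{equation}\label{e.test}
|\nabla\varphi(x)|\geq\alpha_-
\end{equation}
whenever $x\in W$, $\varphi(x)=0$, $\nabla\varphi(x)\neq0$, and $\varphi\geq u$ on $W$ near $x$. Suppose instead that $|\nabla\varphi(x)|<\alpha<\alpha_-$. Let $\nu$ be the direction of $\nabla\varphi(x)$. Take $\theta$ small, then $\rho$ small, and $z=x-(1-2\theta^2)\rho\nu$. Then $\varphi<0$ on $\overline B_{\rho e^{-\theta/3}}(z)$, so this ball misses $W$. Moreover $\overline B_{\rho e^\theta}(z)\subset U$, $u<\alpha\theta\rho$ on this larger ball, and $x\in B_{(1-\theta^2)\rho}(z)$. These conditions are open, so we may take all parameters rational.

Let $\psi$ be a thin collar for the corresponding copy of Proposition \ref{p.cell}(ii). For large $n$, the function equal to $u_n\vee\psi$ in $B_{\rho e^\theta}(z)$ and to $\psi$ elsewhere is admissible for that problem. So $u_n=0$ on $B_{(1-\theta^2)\rho}(z)$. This contradicts $x\in W$ and proves \eqref{e.test}.

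We now build a subsolution which is positive on $W$. The set $W$ contains a neighborhood of $K$, so there is a collar $\psi$ of height $F'$ supported in $W$. Choose $r$ with $W+B_r\subset O'$ and $\psi>F$ on $K+\overline B_r$. Let $V$ be a smooth open set with $W\subset V\Subset W+B_r$, all of whose components meet $W$. For large $n$ each of them contains a component of $\Omega(u_n)$, so $V$ is a wet region. Let $g$ be harmonic in $V\setminus K$, equal to $F$ on $K$, and zero off $V$. Then
\[
w=\psi\vee g\vee\max_{|z|\leq r}u(\cdot+z)
\]
is continuous, equals $F'$ on $K$, and is subharmonic in $U$.

Let $0<\dist(x,W)<r$, and let $y\in W$ be closest to $x$. Then $u$ cannot vanish identically near $y$, since otherwise a small multiple of $|\cdot-x|^2-|y-x|^2$ would violate \eqref{e.test}. So $w(x)>0$, and it follows that $\Omega(w)=W+B_r$.

Finally, let $\varphi$ be a test function for the subsolution condition at $x\in\partial\Omega(w)$. Take $y\in W$ with $|x-y|=r$. Near $x$ we have $\varphi\geq w$ on $\overline{\Omega(w)}$. Hence $\varphi(\cdot+x-y)\geq u$ on $W$ near $y$, and \eqref{e.test} gives $|\nabla\varphi(x)|\geq\alpha_-$. Thus $w$ is admissible for $\M^-_0[O',F']$. For large $n$ we get $\Omega(u_n)\subset\Omega(w)\subset\Omega^-_0[O',F']$, a contradiction.
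\end{proof}

\subsection{Piecewise monotone forcing}

It remains to iterate across the changes of monotonicity. The inequalities involving $m$ in \eqref{e.interval} are proved in the next section.

\begin{proof}[Proof of \eqref{e.sandwich}]
Write $\Omega_\kappa(t)=\Omega(u_\kappa(t))$ and $\Omega^\ep(t)=\Omega(u_1^\ep(t))$. By Lemma \ref{l.strict} and induction, $\Omega_\kappa(t)\Subset\Omega_{\kappa'}(t)$ whenever $\kappa<\kappa'$. By Lemma \ref{l.basic}(iii), it suffices to show that for every $\kappa>1$ and every $i$, w.h.p.
\[
\Omega_{1/\kappa}(t)\subset\Omega^\ep(t)\subset\Omega_\kappa(t)\quad\hbox{for all }t\leq t_i.
\]
For $i=0$ this is Proposition \ref{p.step} with $O=O'=\emptyset$.

Assume the claim for $i$ and all $\kappa>1$. Given $\kappa$, put $\sigma=\kappa^{1/2}$. For $t\in(t_i,t_{i+1}]$ choose $j\in\Z$ with $\sigma^{j-1}\leq F(t)\leq\sigma^j$. Only finitely many $j$ occur. So w.h.p., for all such $t$ at once,
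\begin{align*}
\Omega^\ep(t)&\subset\Omega^\pm_\ep[\Omega_\sigma(t_i),\sigma^j]\subset\Omega^\pm_0[\Omega_\kappa(t_i),\sigma^{j+1}]\subset\Omega_\kappa(t),\\
\Omega^\ep(t)&\supset\Omega^\pm_\ep[\Omega_{1/\sigma}(t_i),\sigma^{j-1}]\supset\Omega^\pm_0[\Omega_{1/\kappa}(t_i),\sigma^{j-2}]\supset\Omega_{1/\kappa}(t).
\end{align*}
In each line we used the inductive hypothesis, Proposition \ref{p.step}, and monotonicity, in that order.
\end{proof}

\section{The pinning interval}

We now show that $\alpha_-\leq m<\alpha_+$. The main tool is the max-min identity
\begin{equation}\label{e.maxmin}
\J_Q[v\wedge w]+\J_Q[v\vee w]=\J_Q[v]+\J_Q[w].
\end{equation}
First we find a pattern of defects which a front cannot cross without releasing a definite amount of energy. The blow-up at the end of the proof follows \cite[Theorem 2.4]{CF}.

\begin{lemma}\label{l.trap}
There are an integer $\ell$, a number $\delta>0$, and an event $\mathcal T$ of positive probability determined by $\Pi\cap B_{2\ell+1}$, with the following property. Let $\mathcal C$ be the family of closed unit lattice cubes meeting $\overline B_\ell$. On $\mathcal T$, no function $w$ satisfies all of:
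\begin{enumerate}[label=(\alph*)]
\item $w$ is an inward minimizer and a $\delta$-minimizer of $\J_{Q_1}$ in $B_{2\ell}$;
\item $\supp w$ meets every cube of $\mathcal C$;
\item $w=0$ a.e.\ on some cube of $\mathcal C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\overline q=\max q$ and $\underline q=\min q$. If $q$ is nonincreasing, let $\mathcal T_\ell$ be the event that $\Pi$ is $1/\ell$-dense in $B_\ell$ and misses $B_{2\ell+1}\setminus B_\ell$. If $q$ is nondecreasing, let it be the event that $\Pi$ misses $B_\ell$ and is $1/\ell$-dense in $B_{2\ell}\setminus B_\ell$. These events have positive probability. For any choice of configurations in $\mathcal T_\ell$, the functions $Q_1(\ell\,\cdot)$ converge locally uniformly in $B_2\setminus\partial B_1$ to
\[
Q_\infty=\overline q\,\one_{B_1}+\underline q\,\one_{B_2\setminus B_1}.
\]

Suppose the lemma fails for $\mathcal T_\ell$, for all large $\ell$ and all $\delta$. Fix $\ell$ and let $\delta\to0$. If $h$ is the harmonic replacement of $w$ in $B_{2\ell-1}$, then (a) bounds $w-h$ in $H^1_0(B_{2\ell-1})$. By (c) and Harnack's inequality, $h$ is locally bounded. So $w$ is bounded in $H^1_{\rm loc}(B_{2\ell-1})$, while the coefficients are equi-Lipschitz. By Lemma \ref{l.minimizers}(i) and (iii), a subsequential limit is a minimizer $w_\ell$ which still satisfies (b) and (c).

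Now let $\ell\to\infty$. By Lemma \ref{l.minimizers}, a subsequence of $\ell^{-1}w_\ell(\ell\,\cdot)$ converges locally uniformly to a minimizer $w$ for $Q_\infty$. It satisfies $\overline B_1\subset\supp w$, and $w(y)=0$ for some $y\in\overline B_1$. The Lipschitz and nondegeneracy bounds give $\Omega(w)$ positive lower density at every point of $\supp w$. So $w>0$ a.e.\ in $B_1$. Harmonic replacement then shows that $w$ is harmonic, and hence positive, in $B_1$. Therefore $|y|=1$.

Blow up at $y$, in coordinates where $e_d$ is the inner normal of $B_1$. The limit is a Lipschitz minimizer for the coefficient equal to $\overline q$ on $\{x_d>0\}$ and $\underline q$ on $\{x_d<0\}$. By Lemma \ref{l.expansion}(i) it equals $\beta x_d$ on $\{x_d\geq0\}$, with $\beta>0$. Blow up again at the origin, applying Lemma \ref{l.expansion}(ii) to the part in $\{x_d<0\}$. We obtain a minimizer $\beta(x_d)_++\beta'(x_d)_-$ with $\beta'\geq0$. Harmonic replacement forces $\beta'=0$.

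Let $\zeta\geq0$ be a test function on $\{x_d=0\}$. Moving the free boundary by $t\zeta$ into $\{x_d>0\}$ changes the energy by $t(\beta^2-\overline q^2)\int\zeta+o(t)$. Moving it into $\{x_d<0\}$ changes the energy by $t(\underline q^2-\beta^2)\int\zeta+o(t)$. Hence $\overline q\leq\beta\leq\underline q$, which is false.
\end{proof}

The next proposition completes the proof of Theorem \ref{t.main}.

\begin{proposition}
We have $\alpha_-\leq m<\alpha_+$.
\end{proposition}
\begin{proof}
Take $K=\overline B_1$. All competitors below lie in $H^1(\R^d)$, take values in $[0,1]$, and equal $1$ on $K$. Write $\J_\ep=\J_{Q_\ep}$.

\emph{Step 1: the radial problem.} For $r>1$ let $g_r=1\wedge(D_r/D_r(e_1))$. Let $\rho(\alpha)$ be the radius for which $g_r$ has slope $\alpha$ on $\partial B_r$. It is continuous and strictly decreasing in $\alpha$. Touching by radial functions at the innermost and outermost free boundary points, we get
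\begin{equation}\label{e.balls}
\Omega^+_0[\emptyset,F]\supset B_{\rho(\alpha_+/F)},\qquad\Omega_0^-[O,F]\subset B_{\rho(\alpha_-/F)}.
\end{equation}
Let $e(r)$ be the energy of $g_r$ for the constant coefficient $m$. This function is smooth, strictly decreasing up to $\rho:=\rho(m)$, and increasing afterwards. By Schwarz symmetrization, $e(r\wedge\rho)$ is the least such energy among competitors supported in $\overline B_r$.

By the ergodic theorem, $Q_\ep^2\to m^2$ weakly-$*$ almost surely. So almost surely, for every $r>1$,
\begin{equation}\label{e.gamma}
\J_\ep[g_r]\to e(r),\qquad\liminf_{\ep\to0}\ \inf_{\supp w\subset\overline B_r}\J_\ep[w]\geq e(r\wedge\rho).
\end{equation}
For the second statement, take a subsequence of competitors converging weakly in $H^1$ and a.e., and apply Egorov's theorem on the wet set of the limit.

Let $q_*=1/(2\Lambda)$, $g=g_{\rho(q_*)}$ and $\rho_*=\rho(q_*)+1$. Then $g$ is an admissible supersolution for $(\emptyset,1;Q_\ep)$, and it minimizes the energy with coefficient $q_*$. Applying \eqref{e.maxmin} with that coefficient gives
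\[
\J_\ep[w\wedge g]\leq\J_\ep[w]-\int_{\Omega(w)\setminus\Omega(g)}(Q_\ep^2-q_*^2).
\]
So $\J_\ep$ has a global minimizer, and it is supported in $\supp g$.

\emph{Step 2: $\alpha_-\leq m$.} By Lemma \ref{l.minimizers}(ii), the global minimizer is admissible for $\M^-_\ep[B_{\rho_*},1]$. Let $F>1$ and $r=\rho(\alpha_-/F)$. By Proposition \ref{p.step} and \eqref{e.balls}, w.h.p.\ the minimizer is supported in $\overline B_r$. Then \eqref{e.gamma} gives $e(r\wedge\rho)\leq e(\rho)$, so $r\geq\rho$. This means $\alpha_-\leq Fm$, and we let $F\downarrow1$.

\emph{Step 3: a chain of minimizers.} Suppose that $\alpha_+\leq m$, and fix a small $\eta>0$. By Proposition \ref{p.step} and \eqref{e.balls}, w.h.p.
\begin{equation}\label{e.swept}
B_{\rho-\eta}\subset\Omega^+_\ep[\emptyset,1].
\end{equation}
Let $\mathcal G$ be the family of closed cubes of the grid $\ep\Z^d$ which meet $B_{\rho_*}$. Let $E_0$ consist of those which meet $B_{\rho-3\eta}$. For $E_0\subset E\subset\mathcal G$, let $j(E)$ be the minimum of $\J_\ep$ among competitors vanishing a.e.\ outside the cubes of $E$. The function $j$ is nonincreasing, and by \eqref{e.maxmin}
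\begin{equation}\label{e.submodular}
j(E\cap E')+j(E\cup E')\leq j(E)+j(E').
\end{equation}

Let $w_0$ be a minimizer for $E_0$. Given $E_k$ and $w_k$, add to $E_k$ one cube $C_{k+1}\in\mathcal G\setminus E_k$ which meets $\supp w_k$, and call the result $E_{k+1}$. Choose a minimizer $w_{k+1}\geq w_k$ for $E_{k+1}$. This is possible because, by \eqref{e.maxmin}, the maximum of $w_k$ and any minimizer for $E_{k+1}$ is again such a minimizer. Stop at the first index $n$ for which no cube can be added.

Every point of $\supp w_n\cap B_{\rho_*}$ is interior to the union of $E_n$. So $w_n$ is a supersolution in $B_{\rho_*}\setminus K$ by Lemma \ref{l.minimizers}(ii). Then $w_n\wedge g$ is admissible for $\M^+_\ep[\emptyset,1]$. By \eqref{e.swept}, $E_n$ contains every cube inside $B_{\rho-\eta}$.

Assign to $C_k$ the energy released when it was added,
\[
\mu(C_k)=j(E_{k-1})-j(E_k)\geq0,
\]
and extend $\mu$ additively. Since $e'(\rho)=0$, \eqref{e.gamma} shows that w.h.p.
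\begin{equation}\label{e.total}
\mu(E_n\setminus E_0)\leq j(E_0)-j(\mathcal G)\leq e(\rho-3\eta)-e(\rho)+\eta^2\leq C\eta^2.
\end{equation}
For every $k$ and every family $\mathcal D\subset E_n\setminus E_0$ we also have
\begin{equation}\label{e.greedy}
j(E_k)-j(E_k\cup\mathcal D)\leq\mu(\mathcal D).
\end{equation}
Indeed, add the cubes of $\mathcal D\setminus E_k$ to $E_k$ in their original order. Each $C_i$ is then added to a subfamily of $E_{i-1}$, and by \eqref{e.submodular} this lowers $j$ by at most $\mu(C_i)$.

\emph{Step 4: counting the traps.} Take $\ell,\delta,\mathcal T$ from Lemma \ref{l.trap}, where we may assume $\ell\geq\sqrt d$. Call $x\in10\ell\Z^d$ a \emph{trap} if $\Pi-x\in\mathcal T$ and
\[
\ep B_{4\ell}(x)\subset B_{\rho-\eta}\setminus B_{\rho-2\eta}.
\]
The events $\{\Pi-x\in\mathcal T\}$ are independent. So w.h.p.\ there are at least $c\eta\ep^{-d}$ traps, with $c>0$ independent of $\eta$.

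For a trap $x$, let $\mathcal D_x$ be the family of cubes meeting $\ep B_{2\ell}(x)$. These families are disjoint and contained in $E_n\setminus E_0$. Among the cubes meeting $\ep\overline B_\ell(x)$, let $C_{k+1}$ be the last one added. Then $w_k=0$ a.e.\ on $C_{k+1}$. Since the chain increases, $\supp w_k$ meets all of these cubes. Moreover $w_k$ is an inward minimizer, and by \eqref{e.greedy} it is a $\mu(\mathcal D_x)$-minimizer in $\ep B_{2\ell}(x)$.

Lemma \ref{l.trap}, applied to $\ep^{-1}w_k(\ep(x+\cdot))$, gives $\mu(\mathcal D_x)>\delta\ep^d$. Summing over the traps and using \eqref{e.total}, we obtain $c\delta\eta\leq C\eta^2$. This is false for small $\eta$, so $\alpha_+>m$.
\end{proof}

\appendix

\section{Basic properties of the extremal solutions}\label{s.appendix}

\begin{proof}[Proof of Lemma \ref{l.basic}]
\emph{The sign $+$.} For large $\rho$ the function $F\wedge\Lambda^{-1}D_\rho$ is admissible for every $Q$. We may restrict attention to admissible $w$ below it.

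Let $h$ be the Perron solution of Laplace's equation in $\Omega(w)\setminus K$ with the boundary values of $w$, extended by $w$ elsewhere. It is continuous, because $0\leq h\leq w$ and $K$ is a union of balls. It is positive on the components of $\Omega(w)$ which meet $K$, and zero on the others. A zero of $h$ is therefore a zero of $w$ or an interior point of $\{h=0\}$. So $h$ is admissible.

Let $h(x)>0$ and suppose that $t=\dist(x,\{h=0\})\leq\dist(x,K)$. Then $h(x)\leq Ct$. Otherwise Harnack's inequality would give $h\geq2\Lambda D_{2t}(\cdot-x)$ on $\partial B_{t/2}(x)$, and Lemma \ref{l.radial}(i) would exclude the nearest zero. By interior estimates,
\[
|\nabla h|\leq C\big(1+F/\dist(\cdot,K)\big).
\]
Also $\psi\leq h\leq F$ for a fixed collar $\psi$. So these functions are equicontinuous, uniformly in $Q$. They are directed downward, and hence $u$ is the uniform limit of a decreasing sequence $h_n$ of them. It is harmonic in $\Omega(u)\cap U$. It is superharmonic in $O$, and therefore positive there. By the maximum principle $\Omega(u)$ is a wet region.

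Let $\varphi$ touch $u$ from below at a zero $x$, with $\nabla\varphi(x)\neq0$. For $\tau\in(0,1)$ and large $M$, the function
\[
\tilde\varphi=(1-\tau)\varphi+M\varphi^2-|\cdot-x|^2
\]
is strictly subharmonic near $x$ and touches $u$ strictly from below. So $h_n-\tilde\varphi$ has local minima at points $x_n\to x$, which must be zeros of $h_n$. Thus $|\nabla\tilde\varphi(x_n)|\leq Q(x_n)$. Letting $n\to\infty$ and $\tau\to0$ shows that $u$ is admissible.

If (ii) failed with a small $c$, we could replace $u$ in $B_r(x)$ by $u\wedge\Lambda^{-1}H_{r/2}(\cdot-x)$. This would be an admissible function vanishing at $x$.

\emph{The sign $-$.} A thin collar $\psi$ is admissible. By the maximum principle the wet set of each admissible function is a wet region, and $\Omega(u)$ is the union of these sets. On a closed ball in $\Omega(u)\cap U$, some admissible function is positive, by compactness. Harmonic replacement in that ball preserves the admissibility of all larger functions. Perron's argument now shows that $u$ is harmonic in $\Omega(u)\cap U$.

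Let $u(x)>0$ and $t=\dist(x,\{u=0\})$, and suppose that $\overline B_{3t}(x)\subset O\setminus K$. Again $u(x)\leq Ct$. Otherwise, by Harnack's inequality and compactness, some admissible $w$ would exceed $2\Lambda D_{2t}(\cdot-x)$ on $\partial B_{t/2}(x)$. Taking the maximum of the two outside that ball would give an admissible function which is positive at the nearest zero of $u$. Hence $u$ is locally Lipschitz in $O\setminus K$, uniformly in $Q$.

Suppose that $\partial O$ is smooth. Then $\psi\leq u\leq g$, where $g$ is the continuous function which is harmonic in $O\setminus K$, equal to $F$ on $K$, and zero off $O$. This gives a global modulus of continuity. By Dini's theorem $u$ is the uniform limit of an increasing admissible sequence $w_n$, so it is subharmonic in $U$.

Let $\varphi$ be a test function at $x\in\partial\Omega(u)$, and put
\[
\tilde\varphi=(1+\tau)\varphi-M\varphi^2+|\cdot-x|^2 .
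\]
For large $M$ this is strictly superharmonic near $x$, and it touches $u$ strictly from above on $\supp u$. So $w_n-\tilde\varphi$ has local maxima relative to $\supp w_n$ at points $x_n\to x$. These points must lie on $\partial\Omega(w_n)$, and therefore $|\nabla\tilde\varphi(x_n)|\geq Q(x_n)$. It follows as before that $u$ is admissible.

\emph{Part (iii).} For either sign, $u$ is a supremum of continuous functions $w\leq F$ which are subharmonic in $U$ and vanish outside $\Omega(u)$. The function $u'$ is harmonic in $\Omega(u')\cap U$ and lies above a collar of height $F'$. The maximum principle gives $w\leq u'$.
\end{proof}

\end{document}
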